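\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\an{\mathrm{an}}
\def\tY{\widetilde Y}
\def\tM{\widetilde M}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Manifolds detected by holomorphic forms]{Manifolds detected by holomorphic forms are virtually abelian or have a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a compact K\"ahler manifold maps to a closed oriented $d$-manifold $M$, and the pullback of the fundamental class has a nonzero $(d,0)$ component. We show that either $\pi_1(M)$ is virtually abelian, or the Laplacian on the universal cover of $M$ is invertible in every degree. The same dichotomy follows for manifolds dominated by the analytification of a smooth projective variety over $\C((t))$.
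\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a geometrically connected projective scheme over $\C((t))$, and let $X^\an$ be its analytification over the completed algebraic closure $K$. By Payne's theorem \cite{Payne09}, this space is the inverse limit of the tropicalizations of $X$, so its topology records what survives in all sufficiently fine tropicalizations. If $X$ may be singular, then every finite connected complex occurs as the homotopy type of $X^\an$, as one sees from unions of coordinate subspaces. For smooth $X$ there are restrictions, and the first case to understand is that of manifolds. Kontsevich and Soibelman proposed that the skeleton of a maximally degenerate Calabi--Yau variety is a limit of Ricci-flat manifolds \cite{KS06}, which suggests that it should obey the Cheeger--Gromoll theorem and have virtually abelian fundamental group.

Here we prove a theorem of this kind with no assumption on curvature or on the canonical class. The only property of the analytification that enters is that its cohomology is detected by holomorphic forms on a nearby complex fiber. The result is therefore a statement about arbitrary compact K\"ahler manifolds, which we now make precise.

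Throughout, $Y$ is a compact connected K\"ahler manifold, $M$ is a closed connected oriented smooth manifold of dimension $d \geq 1$, and $[M] \in H^d(M,\R)$ is the class of integral one.

\begin{definition}
A continuous map $f: Y \rightarrow M$ is holomorphically essential if $f^*[M]$ has nonzero image in $H^d(Y, \cO_Y)$.
\end{definition}

\noindent Since $f^*[M]$ is real, it is equivalent to ask that its $(d,0)$ component be nonzero. When $d = \dim_\C Y$ and $f$ is smooth, the condition says that some holomorphic $d$-form has a nonzero period on a regular fiber, as happens for special Lagrangian fibrations.

\begin{theorem} \label{main}
If there is a holomorphically essential map $Y \rightarrow M$, then exactly one of the following holds.
\begin{enumerate}
\item The group $\pi_1(M)$ is virtually abelian.
\item The Laplacian on square integrable forms on the universal cover $\tM$ has a bounded inverse in every degree.
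\end{enumerate}
\end{theorem}

\noindent The condition on the Hodge type cannot be dropped, as the identity map of a curve of genus two shows. The second alternative never holds when $\pi_1(M)$ is amenable \cite{Brooks81}. For aspherical $M$ it would contradict the zero-in-the-spectrum conjecture, and it is known to be impossible if $\pi_1(M)$ satisfies the strong Novikov conjecture, meaning that the assembly map to the $K$-theory of the reduced group $C^*$-algebra is rationally injective; see \cite{Lott96} and \cite[Chapter~12]{Luck02}. With Bieberbach's theorem, this gives the following.

\begin{corollary} \label{flat}
Suppose there is a holomorphically essential map $Y \rightarrow M$.
\begin{enumerate}
\item If $\pi_1(M)$ is amenable, then it is virtually abelian.
\item If $M$ is aspherical and $\pi_1(M)$ satisfies the strong Novikov conjecture, then $M$ is homotopy equivalent to a flat manifold.
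\end{enumerate}
\end{corollary}

\noindent The hypothesis in (2) holds for every group that embeds coarsely in Hilbert space \cite{STY02}. Returning to analytifications, say that $X^\an$ dominates $M$ if $[M]$ has nonzero pullback under some continuous map $X^\an \rightarrow M$.

\begin{corollary} \label{analytification}
The conclusions of Theorem~\ref{main} and Corollary~\ref{flat} hold for every manifold $M$ dominated by the analytification of a smooth projective variety over $\C((t))$. Conversely, every closed flat manifold is homotopy equivalent to such an analytification.
\end{corollary}

The closest earlier result on degenerations is Cartwright's theorem that the dual complex of a semistable degeneration of surfaces is never a surface of negative Euler characteristic \cite{Cartwright16}. On the K\"ahler side, Carlson and Toledo used harmonic maps to restrict maps onto locally symmetric spaces \cite{CT89}, and Campana and Delzant analyzed solvable quotients of K\"ahler groups \cite{Campana01, Delzant10}. Those methods need geometric or algebraic structure on the target, and none is assumed in Theorem~\ref{main}. We use instead the unitary representations of $\pi_1(M)$. The construction of harmonic forms by passing to limits of representations goes back to Mok and to Korevaar and Schoen \cite{Mok95, KS97}. Proposition~\ref{vanishing} is a version in all degrees of Shalom's property $H_{FD}$ \cite{Shalom04}, and the representation $V \otimes \overline V$ plays a similar role in Ozawa's proof of Gromov's theorem \cite{Ozawa18}.

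Property $H_{FD}$ alone does not control growth, since lattices in Sol have it. The main work is therefore in the amenable case. There we extract a second order estimate from the K\"ahler identities, and use it to show that the spectral density function is doubling. This step is in the spirit of homogenization theory, and of the study of second order Riesz transforms on Lie groups in \cite{ERS99}.

Two questions remain open. We do not know whether the second alternative in Theorem~\ref{main} ever occurs, and so cannot remove the Novikov hypothesis from Corollary~\ref{flat}. Also, since the proof uses complex Hodge theory, it says nothing about analytifications in positive residue characteristic.

\section{Forms with unitary coefficients} \label{unitary}

We first collect the facts we need from Hodge theory. Let $N$ be a closed Riemannian manifold and $V$ a unitary representation of $\pi_1(N)$ on a complex Hilbert space. A $V$-valued form is a smooth form with values in the associated flat bundle. Locally, the Laplacian $\Delta$ acts coordinatewise in an orthonormal basis of $V$, so the elliptic estimates hold with constants independent of $V$. In particular, $\Delta$ is essentially self-adjoint, and an $L^2$ form with spectrum in $[0,A]$ is smooth, with every $C^r$ norm bounded in terms of $A$ and its $L^2$ norm.

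Write $H$ for the orthogonal projection onto harmonic forms. If $\eta$ is closed, then $\eta - e^{-s\Delta}\eta$ is exact, and $e^{-s\Delta}\eta$ tends to $H\eta$ in every $C^r$ norm as $s \rightarrow \infty$. Thus $\eta - H\eta$ is a $C^\infty$ limit of exact forms. We identify $L^2$ forms on a Galois cover of $N$ with group $\Gamma$ with $L^2$ forms on $N$ with values in $\ell^2\Gamma$.

Fix a nonprincipal ultrafilter on the positive integers. The ultrapower $V_\infty$ of $V$ is the Hilbert space of bounded sequences in $V$, modulo those whose norms tend to zero along the ultrafilter.

\begin{lemma} \label{limit}
Let $\eta_j$ be $V$-valued $p$-forms of norm one with spectrum in $[0,\epsilon_j]$, where $\epsilon_j \rightarrow 0$. Then their pointwise ultralimit is a harmonic $V_\infty$-valued form of norm one.
\end{lemma}

\begin{proof}
The derivatives of each order of the $\eta_j$ are uniformly bounded. Hence the ultralimit is smooth, and its formation commutes with differentiation and with integration over compact sets. The lemma follows, since $\|\Delta \eta_j\| \leq \epsilon_j$.
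\end{proof}

Now fix a holomorphically essential map $f: Y \rightarrow M$, which we may take to be smooth, and put $\Gamma = \pi_1(M)$. The K\"ahler identities hold with flat unitary coefficients. For a form $v$ of type $(0,p)$ on $Y$ we have $\partial^* v = 0$, so they give
\begin{equation} \label{kahler}
\|\partial v\|^2 = \|\overline\partial v\|^2 + \|\overline\partial^* v\|^2.
\end{equation}
In particular, $v$ is harmonic if and only if $\partial v = 0$.

For a closed $V$-valued $p$-form $\eta$ on $M$, define
\[
h(\eta) = (H f^*\eta)^{0,p}.
\]
If $H\eta = 0$, then $f^*\eta$ is a limit of exact forms, so $h(\eta) = 0$. Let $\omega = h(\mu)$, where $\mu$ is any $d$-form on $M$ of integral one. The hypothesis on $f$ says that $\omega \neq 0$.

\begin{lemma} \label{product}
Let $\eta$ and $\eta'$ be closed forms on $M$ with values in $V$ and $V'$. Then
\[
h(\eta \wedge \eta') = h(\eta) \wedge h(\eta'),
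\]
where the products are taken with respect to any bounded equivariant bilinear map from $V \times V'$ to a unitary representation.
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be the components of type $(0,*)$ of $f^*\eta$ and $f^*\eta'$. They are $\overline\partial$-closed, and they differ from $h(\eta)$ and $h(\eta')$ by $C^\infty$ limits of $\overline\partial$-exact forms. So $u \wedge u' - h(\eta) \wedge h(\eta')$ is also such a limit, and its harmonic part vanishes. The harmonic part of $u \wedge u'$ is $h(\eta \wedge \eta')$, while $h(\eta) \wedge h(\eta')$ is $\partial$-closed and hence is already harmonic.
\end{proof}

\begin{proposition} \label{vanishing}
If $V$ has no nonzero finite dimensional subrepresentation, then every harmonic $V$-valued form on $M$ is zero.
\end{proposition}

\begin{proof}
Let $\eta$ be harmonic, and let $\eta' = *\overline\eta$, which is a closed $\overline V$-valued form. The Hilbert tensor product $V \otimes \overline V$ has no invariant vectors, because a nonzero invariant Hilbert--Schmidt operator $S$ would give a finite dimensional invariant eigenspace of $S^*S$. Harmonic $d$-forms on $M$ correspond to invariant vectors, so the $V \otimes \overline V$-valued form $\eta \wedge \eta'$ has zero harmonic part. By Lemma~\ref{product}, the product $h(\eta) \wedge h(\eta')$, taken in $V \otimes \overline V$, vanishes at every point of $Y$.

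At each point, the coefficients of this product are finite sums of simple tensors, so they vanish in the algebraic tensor product. Hence the product taken with respect to the inner product $V \times \overline V \rightarrow \C$ also vanishes. But, by Lemma~\ref{product} again, that product is $\|\eta\|^2 \omega$.
\end{proof}

\begin{corollary} \label{nonamenable}
If $\Gamma$ is not amenable, then zero is not in the spectrum of the Laplacian on $\tM$ in any degree.
\end{corollary}

\begin{proof}
Otherwise, Lemma~\ref{limit} gives a nonzero harmonic form on $M$ with values in the ultrapower of $\ell^2\Gamma$. By Proposition~\ref{vanishing}, this ultrapower has a nonzero finite dimensional subrepresentation $W$. Then $W$ is weakly contained in $\ell^2\Gamma$, and so is $W \otimes \overline W$, which contains the trivial representation. This makes $\Gamma$ amenable.
\end{proof}

We also record what happens with trivial coefficients. Let $\alpha_1, \ldots, \alpha_k$ be closed real forms that represent a basis of $H^1(M,\R)$, and put $\theta_a = Hf^*\alpha_a$.

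\begin{lemma} \label{one forms}
There are harmonic $(0,d-1)$-forms $\beta_1, \ldots, \beta_k$ on $Y$ such that
\[
\theta_c^{0,1} \wedge \beta_a = \delta_{ac}\, \omega.
\]
Consequently $k \leq \dim_\C Y$, and the classes of $\theta_a \wedge \theta_b$, for $a < b$, are linearly independent in $H^2(Y,\R)$.
\end{lemma}

\begin{proof}
Apply $h$ to the basis of $H^{d-1}(M,\R)$ dual to the $\alpha_a$, and use Lemma~\ref{product}. The identity shows that the $\theta_a^{0,1}$ are linearly independent at any point where $\omega \neq 0$. Then so are the forms $\theta_a^{0,1} \wedge \theta_b^{0,1}$, which are the harmonic $(0,2)$ components of the classes in question.
\end{proof}

\section{Amenable fundamental groups} \label{amenable}

The hypothesis on $f$ passes to finite covers. Indeed, if $M'$ is a finite connected cover of $M$ and $Y'$ is a component of $Y \times_M M'$, then $H^d(Y,\cO_Y)$ injects into $H^d(Y',\cO_{Y'})$, so $Y' \rightarrow M'$ is holomorphically essential. Also, the image of $\pi_1(Y)$ has finite index in $\Gamma$, for otherwise $f$ would lift to a connected noncompact cover of $M$, whose cohomology vanishes in degree $d$.

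\begin{lemma} \label{characters}
Any character $\chi: \Gamma \rightarrow U(1)$ such that $H^1(M,\chi) \neq 0$ has finite order.
\end{lemma}

\begin{proof}
Passing to a finite cover, we may assume that $\pi_1(Y)$ surjects onto $\Gamma$. We use the structure theorem for jump loci: for each $r$, the characters $\psi \in \Hom(\pi_1(Y), \C^*)$ with $\dim H^1(Y,\psi) \geq r$ form a finite union of torsion translates of subtori. This is due to Simpson for projective $Y$ and to Wang in general \cite{Simpson93, Wang16}.

Suppose $\chi$ has infinite order, and take $r = \dim H^1(Y,\chi)$. Then $\chi$ lies in a translate of a subtorus $T$ as above, and a positive power of $\chi$ lies in $T$. So $T \cap \Hom(\Gamma, \C^*)$ has positive dimension, and contains a one parameter group $e^{s\nu}$ with $\nu \in H^1(M,\R)$ nonzero. Thus $\dim H^1(Y, \chi e^{s\nu}) \geq r$ for all $s$. These groups are computed by the differential $d + s f^*\nu \wedge$, so cup product with $f^*\nu$ must vanish on $H^1(Y,\chi)$; otherwise the dimension would drop for small $s \neq 0$.

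Let $c \in H^1(M,\chi)$ be nonzero. We have shown that $f^*(\nu \cup c) = 0$, so $h(\nu) \wedge h(c) = 0$. By Poincar\'e duality, there is a class $b \in H^{d-1}(M,\chi^{-1})$ with $c \cup b = [M]$, while $\nu \cup b$ lies in $H^d(M,\chi^{-1}) = 0$. Therefore
\[
h(c) \wedge h(b) = \omega \qquad \mbox{and} \qquad h(\nu) \wedge h(b) = 0.
\]
At a point where $\omega \neq 0$, the covector $h(c)$ is nonzero, so $h(\nu)$ is a multiple of it, and these two equations force $h(\nu) = 0$ there. This contradicts Lemma~\ref{one forms}.
\end{proof}

\begin{proposition} \label{only trivial}
Suppose $\Gamma$ is amenable. After passing to finite covers, we may assume that $\pi_1(Y)$ surjects onto $\Gamma$, and that $M$ has no nonzero harmonic $1$-form with values in a unitary representation without invariant vectors.
\end{proposition}

\begin{proof}
By Lemma~\ref{one forms}, the first Betti numbers of the finite covers of $M$ are bounded. Pass to a cover where the maximum is attained, and then to one where $\pi_1(Y)$ surjects onto $\Gamma$.

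Every unitary representation is a Hilbert sum of finite dimensional irreducibles and a representation to which Proposition~\ref{vanishing} applies. So it is enough to show that a finite dimensional irreducible unitary representation $V$ with $H^1(\Gamma,V) \neq 0$ is trivial. By the Tits alternative, the image of $\Gamma$ in the unitary group is virtually solvable, and hence virtually abelian. Thus $V$ is a sum of characters on some subgroup of finite index. Restriction to this subgroup is injective on cohomology, so one of these characters has nonzero $H^1$, and it has finite order by Lemma~\ref{characters}. It follows that some normal subgroup $\Gamma'$ of finite index fixes a nonzero vector, and hence acts trivially on $V$. Now
\[
H^1(\Gamma, V) = \big( H^1(\Gamma',\C) \otimes V \big)^{\Gamma/\Gamma'},
\]
and $\Gamma/\Gamma'$ acts trivially on $H^1(\Gamma',\C)$, by maximality of the Betti number. So $V$ is trivial.
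\end{proof}

\section{Derivatives of low energy functions} \label{derivatives}

In this section and the next, we assume that $\Gamma$ is infinite and that the conclusions of Proposition~\ref{only trivial} hold. Let $\tY$ be the connected cover of $Y$ with group $\Gamma$, and let $\tilde f: \tY \rightarrow \tM$ be the lift of $f$, which is proper and equivariant. We scale the metric so that $Y$ has volume one, and choose the $\alpha_a$ so that the $\theta_a$ are orthonormal. Forms on $Y$ are identified with their pullbacks to $\tY$. Functions denoted by $F$ or $U$ are smooth functions on $\tY$ with all derivatives in $L^2$, so we may integrate by parts freely. We write $( \ , \ )$ for the pointwise bilinear pairing of forms given by the metric, and $\< \ , \ \>$ for the $L^2$ inner product, which is linear in the first variable.

The following proposition says that the differential of a low energy function is nearly a combination of the $\theta_a$, with coefficients that again have low energy.

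\begin{proposition} \label{coefficients}
There are linear operators $E_1, \ldots, E_k$ from $1$-forms to functions on $\tY$, and a constant $C$, such that
\begin{equation} \label{second order}
\|E_a(dF)\| \leq C\|dF\| \qquad \mbox{and} \qquad \|d E_a(dF)\| \leq C\|\Delta F\|
\end{equation}
for all $F$. Furthermore, if $F_j$ has spectrum in $[0,\epsilon_j]$ and $\epsilon_j \rightarrow 0$, then
\begin{equation} \label{expansion}
\Big\| dF_j - \sum_a E_a(dF_j)\, \theta_a \Big\| = o\big(\|dF_j\|\big).
\end{equation}
\end{proposition}

\begin{proof}
Choose a compactly supported $d$-form of integral one on $\tM$, let $\mu_\gamma$ be its translate by $\gamma \in \Gamma$, and put $\nu_\gamma = (\tilde f^*\mu_\gamma)^{0,d}$. Let $\{\varphi_\gamma\}$ be a partition of unity on $\tY$ consisting of the translates of a smooth function with compact support. For a $1$-form $u$, define
\[
e_a(\gamma) = \frac{\< u^{0,1} \wedge \beta_a, \nu_\gamma \>}{\|\omega\|_Y^2} \qquad \mbox{and} \qquad E_a(u) = \sum_\gamma e_a(\gamma) \varphi_\gamma.
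\]
The first inequality in \eqref{second order} is clear, since the supports have bounded overlap.

For the second, take $u = dF$ and $v = \overline\partial F \wedge \beta_a$. Since $\beta_a$ is $\partial$-closed, we have $\partial v = \partial\overline\partial F \wedge \beta_a$. Applying \eqref{kahler} first to $v$ and then to $\overline\partial F$ gives
\[
\|\overline\partial^* v\| \leq \|\partial v\| \leq C \|\partial\overline\partial F\| = \tfrac{C}{2} \|\Delta F\|.
\]
Fix $s \in \Gamma$. The form $\mu_s - \mu_1$ has integral zero on the connected manifold $\tM$, so it is the differential of a compactly supported form. Hence $\nu_s - \nu_1 = \overline\partial \sigma$ with $\sigma$ compactly supported, and $e_a(\gamma s) - e_a(\gamma)$ is a constant times the inner product of $\overline\partial^* v$ with the translate of $\sigma$ by $\gamma$. Therefore
\[
\sum_\gamma |e_a(\gamma s) - e_a(\gamma)|^2 \leq C_s \|\Delta F\|^2.
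\]
On the support of $\varphi_\gamma$ we have $dE_a(u) = \sum_s (e_a(\gamma s) - e_a(\gamma))\, d\varphi_{\gamma s}$, where $s$ runs over a finite set independent of $\gamma$. This proves \eqref{second order}.

To prove \eqref{expansion}, put $R(u) = u - \sum_a E_a(u)\theta_a$. The form $\sum_\gamma \mu_\gamma$ descends to a form $\mu$ of integral one on $M$, and unfolding gives
\[
\<\omega, \nu_\gamma\> = \<\omega, (f^*\mu)^{0,d}\>_Y = \|\omega\|_Y^2.
\]
So $E_a(\theta_c) = \delta_{ac}$, by Lemma~\ref{one forms}, and $R(\theta_c) = 0$. The operator $R$ is equivariant and is defined by integrals over compact sets. It therefore acts, by the same formula, on forms with values in any unitary representation of $\Gamma$, and commutes with the limits in Lemma~\ref{limit}.

If \eqref{expansion} fails, then we may pass to a subsequence and rescale so that $\|dF_j\| = 1$ and $\|R(dF_j)\|$ is bounded below. Lemma~\ref{limit} gives a harmonic $1$-form $u$ on $Y$, with values in the ultrapower $V$ of $\ell^2\Gamma$, such that $R(u) \neq 0$. Since $u$ is a limit of exact forms, its periods on loops in $\tY$ vanish. So its class in $H^1(\pi_1(Y), V)$ comes from $\Gamma$, and $u$ differs by an exact form from $f^*\eta$, for some closed $V$-valued $1$-form $\eta$ on $M$. Then $u = Hf^*H\eta$. By Proposition~\ref{only trivial}, the form $H\eta$ takes values in the invariant vectors, so $u = \sum_a \theta_a \otimes v_a$ for some constant vectors $v_a$. This gives $R(u) = 0$, a contradiction.
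\end{proof}

We also need two estimates for integrals against periodic coefficients.

\begin{lemma} \label{averaging}
Let $g$ be a smooth function on $Y$ of mean zero, and let $\zeta$ be a real coclosed $1$-form on $Y$ that is orthogonal to $\theta_1, \ldots, \theta_k$. Then there is a constant $C$ such that
\begin{align*}
\Big| \int_{\tY} g\, U U' \Big| &\leq C \big( \|dU\| \|U'\| + \|U\| \|dU'\| \big), \\
\Big| \int_{\tY} (dU, \zeta)\, U' \Big| &\leq C\, \|dU\| \|dU'\|.
\end{align*}
\end{lemma}

\begin{proof}
For the first estimate, write $g$ as a divergence on $Y$ and integrate by parts.

For the second, pairing with $\zeta$ defines a class in $H_1(Y,\R)$ that maps to zero in $H_1(\Gamma,\R)$, and so comes from $H_1(\tY,\R)$. By Poincar\'e duality, a lift of this class is represented by a compactly supported coclosed $1$-form $\zeta_0$ on $\tY$. Then $\zeta = d^*\tau + \sum_\gamma \gamma^*\zeta_0$, for some $2$-form $\tau$ on $Y$. The term $d^*\tau$ contributes $\int (dU' \wedge dU, \tau)$, which satisfies the bound. Since $\int (dU, \zeta_0) = 0$, the contribution of $\zeta_0$ is unchanged when we subtract from $U'$ its mean over a connected compact smooth domain $B$ containing the support of $\zeta_0$. By the Poincar\'e inequality, that contribution is at most $C\|dU\|_{L^2(B)} \|dU'\|_{L^2(B)}$. Now sum over the translates of $B$.
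\end{proof}

\section{Polynomial growth} \label{growth}

Let $N(\lambda)$ be the von Neumann $\Gamma$-dimension of the space of $L^2$ functions on $\tY$ with spectrum in $[0,\lambda]$. This is the integral over a fundamental domain of the diagonal of the kernel of the spectral projection, and it is finite.

\begin{proposition} \label{doubling}
There is an integer $m$ such that $N(\lambda) \leq m N(\lambda/2)$ for all sufficiently small $\lambda > 0$.
\end{proposition}

\noindent The idea is that, at small energy, the Laplacian is asymptotically a sum of squares of $k$ commuting operators. Multiplication by a plane wave translates their joint spectrum, and a ball in $\R^k$ is covered by boundedly many balls of half its radius.

To make this precise, fix a sequence $\lambda_j \rightarrow 0$. We work with bounded sequences of functions, suppress the index $j$, and take inner products in the ultrapower of $L^2(\tY)$. Say that a bounded sequence $U$ is \emph{slow} if $\|dU\| = O(\sqrt\lambda)$, and put
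\[
\nabla_a U = \lambda^{-1/2} (dU, \theta_a).
\]
This is a bounded sequence. It depends on the sequence $U$, and not only on its class in the ultrapower.

Let $\cK_A$ be the closed subspace of the ultrapower represented by sequences with spectrum in $[0,A\lambda]$, and let $P_A$ be the orthogonal projection onto it. If $U$ is slow, then $\|U - P_A U\|^2 = O(1/A)$. The operators $\lambda^{-1}\Delta$ induce a bounded self-adjoint operator $L$ on each $\cK_A$. We have $0 \leq L \leq A$ on $\cK_A$, while $L \geq A$ on the orthogonal complement of $\cK_A$ in any larger $\cK_{A'}$. In particular, a vector in $\cK_{A'}$ whose $L$-spectrum is contained in $[0,A)$ lies in $\cK_A$.

For a bounded sequence $F$ with spectrum in $[0,A\lambda]$, put $F_a = \lambda^{-1/2}E_a(dF)$. By Proposition~\ref{coefficients}, the sequence $F_a$ is slow, and
\begin{equation} \label{dF}
\lambda^{-1/2}\, dF = \sum_a F_a \theta_a + o(1).
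\end{equation}
The rule $F \mapsto F_a$ defines a bounded operator $D_a$ from $\cK_A$ to the ultrapower. Let $\cW \subset \cK_2$ be the spectral subspace of $L$ for $[0,1]$. It contains $\cK_1$.

\begin{lemma} \label{commuting}
The operators $D_a$ preserve $\cW$. On $\cW$ they are skew-adjoint, they commute, and $L = -\sum_a D_a^2$.
\end{lemma}

\begin{proof}
We claim that, for $F$ as above and any slow sequences $U$ and $U'$,
\begin{align}
\<\nabla_a U, U'\> &= -\<U, \nabla_a U'\>, \label{skew} \\
\<\nabla_a F, U\> &= \<F_a, U\>, \label{first} \\
\<LF, U\> &= \textstyle\sum_b \<F_b, \nabla_b U\>, \label{laplace} \\
\<F_a, \nabla_b U\> &= \<F_b, \nabla_a U\>. \label{curl}
\end{align}
Equation \eqref{skew} holds because $\theta_a$ is coclosed. Equation \eqref{first} follows from \eqref{dF} and the first estimate in Lemma~\ref{averaging}, since $(\theta_c, \theta_a)$ has mean $\delta_{ac}$. Equation \eqref{laplace} follows by substituting \eqref{dF} into $\lambda^{-1}\<dF, dU\>$.

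For \eqref{curl}, we may assume $a \neq b$. By Lemma~\ref{one forms}, there is a real harmonic $2$-form $\tau$ on $Y$ such that
\[
\<\theta_c \wedge \theta_e, \tau\>_Y = \delta_{ca}\delta_{eb} - \delta_{cb}\delta_{ea}
\]
for all $c$ and $e$. Define $1$-forms $\zeta_c$ by the pointwise identity $(u, \zeta_c) = (\theta_c \wedge u, \tau)$. They are coclosed, because $\theta_c \wedge dg$ is exact for every function $g$ on $Y$. Furthermore, the forms $\zeta_a - \theta_b$, $\zeta_b + \theta_a$, and $\zeta_c$ for $c \neq a, b$, are all orthogonal to $\theta_1, \ldots, \theta_k$. Since $\tau$ is coclosed, \eqref{dF} gives
\[
0 = \lambda^{-1} \int_{\tY} (dF \wedge d\overline U, \tau) = \lambda^{-1/2} \sum_c \int_{\tY} F_c\, (d\overline U, \zeta_c) + o(1).
\]
Both $F_c$ and $U$ are slow. So, by the second estimate in Lemma~\ref{averaging}, we may replace $\zeta_a$ by $\theta_b$, replace $\zeta_b$ by $-\theta_a$, and discard the other terms, with an error of $O(\sqrt\lambda)$. This proves \eqref{curl}.

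Now let $F$ and $F'$ represent vectors in any of the spaces $\cK_A$. Taking $U = F'$ in these identities gives
\begin{gather*}
\<D_aF, F'\> = -\<F, D_aF'\>, \qquad \<D_aF, D_bF'\> = \<D_bF, D_aF'\>, \\
\<LF, F'\> = \textstyle\sum_b \<D_bF, D_bF'\>.
\end{gather*}
So it only remains to show that $D_a$ preserves $\cW$. Since $F_b$ and $F'_a$ are slow, they too may be used as test functions. Applying \eqref{laplace}, then \eqref{skew}, and then \eqref{curl} for $F'$, we find
\[
\<LF, F'_a\> = \sum_b \<F_b, \nabla_b F'_a\> = -\sum_b \<\nabla_b F_b, F'_a\> = -\sum_b \<\nabla_a F_b, F'_b\>.
\]
By \eqref{skew}, the last expression is skew-Hermitian in $F$ and $F'$. Hence
\[
\<LF, D_aF'\> = -\<D_aF, LF'\> = \<F, D_aLF'\>.
\]
In other words, $P_A D_a : \cW \rightarrow \cK_A$ intertwines the actions of $L$, for every $A \geq 2$. Its image therefore has $L$-spectrum in $[0,1]$, and lies in $\cW$. Since $F'_a$ is slow, $P_AD_aF'$ tends to $D_aF'$ as $A \rightarrow \infty$, and the lemma follows.
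\end{proof}

\begin{proof}[Proof of Proposition~\ref{doubling}]
Choose a finite set $T \subset \R^k$ such that every point of the closed unit ball is within distance $1/2$ of $T$, and let $m$ be its cardinality. Suppose that $N(\lambda_j) > mN(\lambda_j/2)$ for some sequence $\lambda_j \rightarrow 0$, and use this sequence in the constructions above.

For $t \in T$, put $\theta_t = \sum_a t_a\theta_a$ and
\[
d_tU = dU + i\sqrt\lambda\, U \theta_t.
\]
The operator $\Delta_t = d_t^*d_t$ commutes with $\Gamma$. Since $\theta_t$ is exact on $\tY$, this operator is conjugate to $\Delta$ under multiplication by a function of absolute value one. Such a conjugation does not change the diagonal of a kernel, so the spectral subspace of $\Delta_t$ for $[0,\lambda/2]$ has $\Gamma$-dimension $N(\lambda/2)$. Comparing dimensions, we find for each $j$ a function of norm one with $\Delta$-spectrum in $[0,\lambda]$ that is orthogonal to all $m$ of these subspaces.

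Define $\cK^t_A$, $P^t_A$, and $L^t$ as before, with $\Delta_t$ in place of $\Delta$. We have just produced a unit vector in $\cK_1 \subset \cW$ that is orthogonal to $\cK^t_{1/2}$ for every $t \in T$. To reach a contradiction, we show that $\cW$ is contained in the sum of these spaces.

For $F \in \cW$ and slow $U$, expand $\lambda^{-1}\<d_tF, d_tU\>$. By \eqref{skew}, \eqref{first}, and the first estimate in Lemma~\ref{averaging}, its limit is
\[
\Big\< \Big(L - 2i\sum_a t_aD_a + |t|^2\Big)F, U \Big\> = \<Q_tF, U\>, \qquad \mbox{where } Q_t = \sum_a (iD_a - t_a)^2.
\]
A bounded sequence $U$ is slow if and only if $\|d_tU\| = O(\sqrt\lambda)$. So we may take $U$ to represent any vector in $\cK^t_A$, and then the same limit equals $\<F, L^tU\>$. Thus $P^t_A : \cW \rightarrow \cK^t_A$ intertwines $Q_t$ and $L^t$.

By Lemma~\ref{commuting}, the operators $iD_a$ on $\cW$ are self-adjoint and commute, and their joint spectrum lies in the closed unit ball. Every vector in $\cW$ is therefore a sum over $t \in T$ of vectors $F^t \in \cW$ with $Q_t$-spectrum in $[0,1/4]$. The vector $P^t_AF^t$ then has $L^t$-spectrum in $[0,1/4]$, so it lies in $\cK^t_{1/2}$. Letting $A \rightarrow \infty$ shows that $F^t$ lies in $\cK^t_{1/2}$, as required.
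\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\Gamma$ is not amenable, then the first alternative fails and the second holds, by Corollary~\ref{nonamenable}. Suppose $\Gamma$ is amenable. By Brooks's theorem \cite{Brooks81}, zero is in the spectrum on functions of any Galois cover of a closed manifold with group $\Gamma$, so the second alternative fails. We must show that $\Gamma$ is virtually abelian. We may assume that it is infinite, and pass to covers as in Proposition~\ref{only trivial}.

By Brooks's theorem again, $N(\lambda)$ is positive for every $\lambda > 0$. Iterating Proposition~\ref{doubling} gives
\[
N(\lambda) \geq c\lambda^s
\]
for small $\lambda$, where $c > 0$ and $s = \log_2 m$. Hence the heat kernel of $\tY$ at a large time $r$ is at least $c'r^{-s}$ somewhere on the diagonal. On the other hand, Varopoulos's theorem says that if the balls of radius $r$ in $\Gamma$ have at least a constant times $r^D$ elements, then this heat kernel is $O(r^{-D/2})$ \cite{VSC92}. So, for $D > 2s$, there are arbitrarily large $r$ for which these balls have at most $r^D$ elements. By Gromov's theorem, in the form proved by van den Dries and Wilkie \cite{Gromov81, DW84}, it follows that $\Gamma$ is virtually nilpotent. (See also \cite[Theorem~2.55(5)]{Luck02} for this implication.)

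Passing to one more finite cover, assume that $\Gamma$ is nilpotent and torsion free. The kernel of the cup product $\bigwedge^2 H^1(\Gamma,\R) \rightarrow H^2(\Gamma,\R)$ is dual to $([\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]]) \otimes \R$, and it vanishes by Lemma~\ref{one forms}. So the Malcev Lie algebra of $\Gamma$ is abelian, and $\Gamma$ is abelian.
\end{proof}

\section{Manifolds dominated by analytifications} \label{degenerations}

We now deduce Corollary~\ref{analytification}. The link with Theorem~\ref{main} is the standard description of the cohomology of a dual complex as the weight zero part of a mixed Hodge structure; see \cite{Berkovich09} for its interpretation in terms of analytifications.

\begin{proposition} \label{nearby}
Let $X$ be a smooth, geometrically connected, projective variety over $\C((t))$. If $X^\an$ dominates $M$, then there is a holomorphically essential map to $M$ from a smooth complex projective variety.
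\end{proposition}

\begin{proof}
After replacing $t$ by a root of $t$, we may choose a projective strictly semistable model of $X$ over $\C[[t]]$. Then $X^\an$ is homotopy equivalent to the dual complex $\Sigma$ of the special fiber $X_0$ \cite{Berkovich99}. So there is a map $g: \Sigma \rightarrow M$ with $g^*[M] \neq 0$.

By Artin approximation, there is a flat projective family $\pi: \cX \rightarrow S$ over a complex disc that agrees with this model modulo $t^2$. The total space is smooth along $X_0$, since its Zariski tangent spaces there depend only on the family modulo $t^2$. After shrinking $S$, the fibers $X_s$ for $s \neq 0$ are smooth and connected, and $\cX$ deformation retracts onto $X_0$. There is a natural homotopy class of maps $X_0 \rightarrow \Sigma$, which identifies $H^d(\Sigma,\C)$ with $W_0H^d(X_0,\C)$. Let $f$ be the composite
\[
\cX \longrightarrow X_0 \longrightarrow \Sigma \stackrel{g}{\longrightarrow} M.
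\]

Since $X_0$ has simple normal crossings, the kernel of $H^d(X_0,\C) \rightarrow H^d(X_0,\cO_{X_0})$ is the piece $F^1$ of the Hodge filtration, which meets $W_0$ only in zero. By Steenbrink's theorem \cite{Steenbrink76}, the sheaf $R^d\pi_*\cO_{\cX}$ is locally free and its formation commutes with base change. The class $f^*[M]$ defines a section of this sheaf that is nonzero at the origin, and hence at nearby points. So the restriction of $f$ to $X_s$ is holomorphically essential, for small $s \neq 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{analytification}]
The first statement follows from Proposition~\ref{nearby}. For the second, let $\Gamma$ be the fundamental group of a closed flat $d$-manifold, with translation lattice $\Lambda$ and finite holonomy group $G$. Since $H^2(G, \Lambda \otimes \Q) = 0$, we may regard $\Gamma$ as a subgroup of $(\Lambda \otimes \Q) \rtimes G$. Let $\mathbf T$ be the torus over $K$ with cocharacter lattice $\Lambda$. Choose compatible roots of $t$, and let $(v,g) \in \Gamma$ act on $\mathbf T$ by $z \mapsto t^v \cdot g(z)$.

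The tropicalization map from $\mathbf T^\an$ to $\Lambda \otimes \R$ is equivariant, so $\Gamma$ acts freely and properly discontinuously on $\mathbf T^\an$. The quotient by $\Lambda$ is the analytification of the $d$th power of the Tate curve with parameter $t$, on which $G$ acts freely by algebraic automorphisms. Its quotient $X$ by $G$ is smooth and projective. It is defined over a finite extension of $\C((t))$, which is again a field of complex Laurent series. Finally, $\mathbf T^\an$ is contractible \cite{Berkovich90}, and $X^\an = \mathbf T^\an/\Gamma$ has the homotopy type of a finite complex. So $X^\an$ is a $K(\Gamma,1)$, and is homotopy equivalent to the given flat manifold.
\end{proof}

\end{document}
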